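\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Boundary Harnack Inequality]{The critical H\"older exponent for the Boundary Harnack Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Boundary Harnack inequality for uniformly elliptic equations in non-divergence form holds in $C^{0,\alpha}$ domains above a critical exponent $\alpha_*(n,\Lambda/\lambda)<1/2$, and fails below it. We compute $\alpha_*$ for all ellipticity ratios in dimensions $3$ and $4$, and for $\Lambda/\lambda\ge n-2$ in every dimension. For $\Lambda/\lambda>n-2$ we also find the sharp condition on the modulus of continuity of the boundary.
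\end{abstract}

\maketitle

\section{Introduction}

In this paper we study how rough a graph domain can be if the Boundary Harnack inequality is to hold for all non-divergence operators with given ellipticity constants. The H\"older exponent $1/2$ is known to be the threshold when these constants are unrestricted. We show that it is never the threshold once they are fixed.

Let $n\ge3$ and write $x=(x',x_n)$. Balls in $\R^{n-1}$ carry a prime, and $B'_r$ is centered at $0$. A \emph{modulus} is an increasing homeomorphism $\omega$ of $[0,\infty)$. Given $g:B_1'\to\R$ with
$$|g(x')-g(y')|\le\omega(|x'-y'|),\qquad g(0)=0,$$
we set
$$h_\Gamma(x):=x_n-g(x'),\qquad \Gamma:=\{h_\Gamma=0\},\qquad \mathcal C_r:=\{|x'|<r,\ 0<h_\Gamma<r\}.$$
We consider operators
$$\mathcal Lu:=\tr(A(x)D^2u),\qquad \lambda I\le A\le\Lambda I,\qquad K:=\Lambda/\lambda,$$
with $A$ symmetric and measurable, and solutions in $W^{2,n}_{loc}$. We say that \emph{Boundary Harnack holds for $\omega$} if there is $C=C(n,K,\omega)$ such that, for all such $g$ and $\mathcal L$,
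\begin{equation}\label{BH}
C^{-1}\le\frac uv\le C\quad\text{in }\mathcal C_{1/2}
\end{equation}
whenever $u,v$ are positive solutions in $\mathcal C_1$ which vanish continuously on $\Gamma$ and equal $1$ at $e_n/2$.

\begin{thm}\label{T1}
There is $\alpha_*=\alpha_*(n,K)<1/2$ such that, for every $L>0$, Boundary Harnack holds for $\omega(t)=Lt^\alpha$ if $\alpha_*<\alpha\le1$, and fails if $0<\alpha<\alpha_*$. Moreover:
\begin{enumerate}
\item[(i)] If $K\ge n-2$, in particular if $n=3$, then
$$\alpha_*=\frac12-\frac1{2(n-2)K}.$$
For $K<n-2$ this number is an upper bound for $\alpha_*$.
\item[(ii)] If $K<n-2$, then
\begin{equation}\label{lat}
\alpha_*\ge\frac{(n-2)(K^2-1)}{(n-2)(2K^2-1)+K},\qquad\text{with equality if }n=4.
\end{equation}
\item[(iii)] If $K>1$, and either $K\ge n-2$ or $n=4$, then Boundary Harnack fails also at $\alpha=\alpha_*$.
\item[(iv)] We have $\alpha_*\le C(n)(K-1)$, and $\alpha_*\ge\frac12-C(K)\frac{\log n}n$ if $K>1$.
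\end{enumerate}
\end{thm}

In particular \eqref{BH} holds in every $C^{0,1/2}$ domain, for every $\mathcal L$. When $K>n-2$ we can go beyond the H\"older scale.

\begin{thm}\label{T2}
Let $K>n-2$, and let $\omega$ be a modulus with $\omega(t)/\sqrt t$ nonincreasing. Boundary Harnack holds for $\omega$ if and only if
\begin{equation}\label{dini}
\int_0^1\left(\frac{\omega(t)}{t^{\alpha_*}}\right)^{\frac1{1-\alpha_*}}\frac{dt}t<\infty.
\end{equation}
\end{thm}

For all $n$ and $K$ we express $\alpha_*$ through an exponent which compares the capacities of the two Pucci operators in $\R^{n-1}$, see \eqref{char}. When $n\ge5$ and $1<K<n-2$ we do not obtain a closed formula, and we leave the case $\alpha=\alpha_*$ open. The natural guess, that equality always holds in \eqref{lat}, is false: for fixed $K>1$ it contradicts (iv) when $n$ is large.

In Lipschitz domains \eqref{BH} goes back to \cite{An,D,W} for the Laplacian, and to \cite{CFMS,FGMS} for variable coefficients. For operators in divergence form it holds in all H\"older domains \cite{BB1,BBB}. For the Laplacian, Aikawa \cite{A2,A3} showed that the Dini condition, which is \eqref{dini} with $\alpha_*=0$, is sufficient and sharp. In non-divergence form, Bass and Burdzy \cite{BB2} proved \eqref{BH} for $\alpha>1/2$ and gave a counterexample for each $\alpha<1/2$. By Theorem \ref{T1}, the ellipticity ratio of such examples must blow up as $\alpha\to1/2$. Analytic proofs for $\alpha>1/2$ are due to Kim and Safonov \cite{KiS} and to De Silva and Savin \cite{DS1}. In \cite{DS2} the latter authors reached all $\alpha>0$ for coefficients independent of $x_n$. They also treated bounded graphs in the plane, which is why we take $n\ge3$.

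We follow the scheme of \cite{DS1,DS2}. Along a vertical chain of balls, either the complement of the domain has small capacity and a Harnack inequality holds in measure, or it has large capacity and subsolutions decay. The difficulty is that, when $A$ depends on $x_n$, an obstacle may have large capacity at one height and very small capacity lower down. We use the regularity of $g$ to bound this loss, and we exploit the little capacity which remains at the contact points of the Alexandrov--Bakelman--Pucci (ABP) estimate.

We normalize $\lambda=1$, $\Lambda=K$, and denote by $\M^+(X)$ and $\M^-(X)$ the maximum and minimum of $\tr(AX)$ over $I\le A\le KI$. A continuous function $\varphi$ is a \emph{subsolution} if $\M^+(D^2\varphi)\ge0$, and a \emph{supersolution} if $\M^-(D^2\varphi)\le0$, in the viscosity sense. Solutions of $\mathcal Lu=0$ are both. For a ball $B$, we write $tB$ for the concentric ball with $t$ times the radius. Our basic tool is the Weak Harnack inequality, see \cite[Theorem 4.8]{CC}.

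\begin{thm}\label{WH}
If $\varphi\ge0$ is a supersolution in $B$ and $|\{\varphi\ge1\}|\ge\theta|B|$, then $\varphi\ge c(\theta)>0$ in $\frac12B$. If $\varphi\ge0$ is a subsolution in $B$, then $\sup_{\frac12B}\varphi\le C|B|^{-1}\int_B\varphi$.
\end{thm}

In Section 2 we introduce the capacities and state two criteria, one for the validity and one for the failure of \eqref{BH}. They are proved in Sections 3 and 4. In Section 5 we estimate the capacities and deduce Theorems \ref{T1} and \ref{T2}. Section 6 contains an application to continuous coefficients.

\section{Capacities and two criteria}

Let $d:=n-1$. For $0<\rho\le1$, a \emph{$\rho$-set} is a finite nonempty union $E\subset\R^d$ of closed balls of radius $\rho$ with centers in $\overline{B'_1}$. We write $E^{(j)}$ for the union of the concentric balls of radius $j\rho$. Let $\psi_E^\pm$ solve
$$\M^\pm(D^2\psi_E^\pm)=0\ \text{ in }B'_{10}\setminus E,\qquad\psi_E^\pm=1\ \text{ on }E,\qquad\psi_E^\pm=0\ \text{ on }\p B'_{10},$$
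and set
$$\cp^\pm(E):=\min_{\overline{B'_5}}\psi_E^\pm.$$
These functions are continuous, and they are $C^2$ in $\overline{B'_{10}}\setminus E$ by the Evans--Krylov theory \cite[Chapters 6, 8, 9]{CC}. Since $\psi_E^\pm\le1$, we have $\M^\pm(D^2\psi_E^\pm)\le0$ in all of $B'_{10}$. In particular both are supersolutions, and the minimum above is attained on $\p B_5'$. Theorem \ref{WH} gives
\begin{equation}\label{c1}
\psi_E^\pm\ge c\ \text{ on }E^{(3)},\qquad\inf_{B'(k,1/2)}\psi_E^\pm\le C\cp^\pm(E)\ \text{ if }|k|\le1.
\end{equation}
The Harnack inequality and the $C^{2}$ estimates give
\begin{equation}\label{c2}
\sup_{\p B_5'}\psi_E^\pm+\|\psi_E^\pm\|_{C^2(\{6\le|x'|\le10\})}\le C\cp^\pm(E).
\end{equation}
Here $c,C$ depend only on $n,K$.

\begin{defn}
Let $\sigma>0$. Property $(P_\sigma)$ holds if for each $\eta>0$ there is $c(\eta)>0$ such that, for all $\rho$ and all $\rho$-sets $E$,
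$$\cp^+(E)\ge\eta\quad\Longrightarrow\quad\cp^-(E)\ge c(\eta)\rho^\sigma.$$
We denote by $\sigma_*=\sigma_*(n,K)$ the infimum of these $\sigma$.
\end{defn}

\begin{thm}\label{pos}
Assume $(P_\sigma)$, and let $\kappa:=\sigma/(\sigma+2)$. Boundary Harnack holds for every modulus $\omega$ such that
\begin{equation}\label{int}
\int_0^1\left(\frac t{\omega^{-1}(t)}\right)^\kappa dt<\infty.
\end{equation}
\end{thm}

Given $\omega$ and $\eta>0$, we call a pair of positive numbers $(h,N)$ \emph{admissible} if, for some $\rho$, there is a $\rho$-set $E$ with
$$\cp^+(E)\ge\eta,\qquad\cp^-(E)\le N^{-2},\qquad\omega(\rho h/N)\ge h.$$

\begin{thm}\label{neg}
Let $\omega$ be a subadditive modulus and $\eta>0$. Assume that for every large $M$ there is a finite sequence of admissible pairs $(h_m,N_m)$, $m\ge1$, with
\begin{equation}\label{seq}
\begin{gathered}
(1-M^{-1})h_m\le h_{m+1}\le h_m\le M^{-1},\qquad\sum h_m\ge M,\\
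Mm\le N_m\le N_{m+1}\le2N_m.
\end{gathered}
\end{equation}
Then there are a function $g$ with modulus $\omega$, an operator $\mathcal L$ with coefficients smooth in $\{h_\Gamma>0\}$, and positive solutions $u,v_1,v_2,\dots$ in $\mathcal C_1$, vanishing continuously on $\Gamma$ and equal to $1$ at $e_n/2$, such that
$$\sup_{\mathcal C_r}\frac{v_i}u\to\infty\qquad\text{for every }r\in(0,1).$$
\end{thm}

Both proofs use a Harnack inequality in measure. It is a variant of \cite[Lemma 2.1]{DS2}, see also \cite{A1}. A \emph{median} of $u$ on a ball is a number $\mu$ such that $\{u\ge\mu\}$ and $\{u\le\mu\}$ each fill at least half of the ball.

\begin{lem}\label{cross}
Let $u,\Psi\ge0$ be continuous in a ball $B\subset\R^n$, and assume that $au+\Psi$ is a supersolution in $\{\Psi<1\}$ for every $a\ge0$. There are positive constants $c_\theta$ (for $0<\theta<1$), $\eta_0$ and $b$, depending also on $n,K$, with the following properties.
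\begin{enumerate}
\item[(i)] If $\inf_{\frac12B}\Psi\le c_\theta^2$ and $|\{u\ge\mu\}|\ge\theta|B|$, then $|\{u<c_\theta\mu\}\cap\frac12B|<\theta|B|$.
\item[(ii)] If $\inf_{\frac12B}\Psi\le\eta_0$, and $\mu,\mu'$ are medians of $u$ on two balls contained in $\frac12B$, each of measure at least $8^{-n}|B|$, then $\mu'\ge e^{-b}\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\mu>0$. The functions $\min\{u/\mu+\Psi,1\}$ and $\min\{\Psi,1\}$ are supersolutions in $B$. Let $c_\theta:=c(\theta)/2$, with $c(\theta)$ from Theorem \ref{WH}. Then $u/\mu+\Psi\ge2c_\theta$ in $\frac12B$. Also $|\{\Psi\ge c_\theta\}|<\theta|B|$, since otherwise $\Psi\ge2c_\theta^2$ in $\frac12B$. This proves (i), and (ii) follows by taking $\theta=8^{-n}/4$.
\end{proof}

\section{Proof of Theorem \ref{pos}}

In this section constants depending on $n,K,\sigma,\omega$ are called universal. Let $u,v$ be as in \eqref{BH}, extended by $0$ below $\Gamma$. By the interior Harnack inequality,
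\begin{equation}\label{top}
|\log u|,\ |\log v|\le C\quad\text{in }\{|x'|\le9/10,\ 1/8\le h_\Gamma\le7/8\}.
\end{equation}
With universal constants $c_1\le1/100$ and $C_1\ge2$ to be chosen, we set
$$r(t):=\min\{\omega^{-1}(t),c_1t\},\qquad N(w):=C_1\left(w^{\kappa-1}\int_w^1r(t)^{-\kappa}dt+\log\frac1{r(w)}\right).$$
The function $N$ is decreasing on $(0,1)$. Fubini's theorem, the inequality $\log(w/r)\le\kappa^{-1}(w/r)^\kappa$ and \eqref{int} give
\begin{equation}\label{Nint}
\int_0^1N(w)\,dw<\infty.
\end{equation}
Let $D_R:=\{|x'|\le R,\ 0\le h_\Gamma\le1/2\}$. The proof has three steps. The first is the main one, and the other two adapt the iterations of \cite{CFMS,DS1}.

\medskip

\textit{Step 1.} There is a universal $C_0$ such that the following holds for all $w$ below a small universal constant, with $\ell:=C_0w<R\le7/8$. Let $z\ge0$ be continuous in $D_R$, zero on $\Gamma$, and a subsolution in the interior. If $\{z>0\}$ is contained in one of the two sets $\{u<e^{-N(w)}\}$, $\{u>e^{N(w)}\}$, then
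\begin{equation}\label{half}
\sup_{D_{R-\ell}}z\le\frac12\sup_{D_R}z.
\end{equation}
The same holds with $v$ in place of $u$.

For $C_1$ large, \eqref{top} shows that $z=0$ where $h_\Gamma\ge1/8$. Thus $z$, extended by $0$, is a subsolution in $B'_R\times\R$. Assume by contradiction that $z\le1$ and $z(x_0)\ge1/2$ for some $x_0\in D_{R-\ell}$. In $B(x_0,\ell)$ the function
$$q:=\frac14+\frac4{\ell^2}|x-x_0|^2-z$$
satisfies $\M^-(D^2q)\le C\ell^{-2}$. It is nonnegative on the boundary, and $q(x_0)\le-1/4$. Let $G$ be the set where $q$ agrees with the convex envelope in $B(x_0,2\ell)$ of $\min\{q,0\}$ extended by $0$. The ABP estimate \cite[Theorem 3.2]{CC} gives $1/4\le C\ell^{-1}|G|^{1/n}$, that is
\begin{equation}\label{G}
|G|\ge c\ell^n.
\end{equation}
We will show that each vertical section of $G$ has diameter at most $4w$. Then $|G|\le Cw\ell^{n-1}$, which contradicts \eqref{G} for $C_0$ large.

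Fix $y\in G$. Since $q(y)\le0$, we have $z(y)\ge1/4$ and $|y-x_0|\le\ell/2$. In particular $0<h_\Gamma(y)<1/8$. A supporting plane of the envelope at $y$ has slope at most $1/\ell$. Hence there is a quadratic polynomial $P$ with $D^2P=8\ell^{-2}I$ and
\begin{equation}\label{P}
P\ge z\ \text{ in }B(x_0,\ell),\qquad P(y)=z(y),\qquad P\ge1/8\ \text{ in }B(y,\ell/72).
\end{equation}

\smallskip

\emph{Claim 1. If $s\le c_1\ell$, then $z$ does not vanish on half of $B(y,s)$.}

The function $P+4\ell^{-2}(s^2-|x-y|^2)-z$ differs from $-z$ by an affine function, so it is a nonnegative supersolution in $B(y,s)$. It is at least $1/8$ on $\{z=0\}$, and at most $4c_1^2$ at $y$. The claim follows from Theorem \ref{WH} if $c_1$ is small. This fixes $c_1$.

\smallskip

For a small universal $c_2\le1$ let
$$s(t):=\max\{r(t),\ c_2w^{1-\kappa}r(t)^\kappa\},\qquad w\le t\le1/8.$$
Note that $s(t)\le\max\{r(t),w\}\le t$.

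\smallskip

\emph{Claim 2. If $w\le t\le1/8$ and $s\le s(t)$, then Lemma \ref{cross}(ii) applies to $u$ in $B:=B(y+4te_n,s)$.}

For $w\le r(1/8)$ the ball $B$ lies in $\{|x'|<9/10,\ h_\Gamma<7/8\}$. The set $B\cap\{h_\Gamma\le0\}$ projects into
$$F:=\{x':\ |x'-y'|\le s,\ g(x')\ge y_n+3t\}.$$
If $F$ is empty we take $\Psi=0$. Otherwise $s>r(t)$, because $g(y')<y_n$. With $\rho:=r(t)/s<1$, the definition of $s(t)$ then gives
\begin{equation}\label{sw}
(s/w)^2\le c_2^{2+\sigma}\rho^\sigma\le1.
\end{equation}
Cover $F$ by finitely many closed balls of radius $r(t)$ centered in $F$. Their union is $y'+sE$, with $E$ a $\rho$-set. On this union $g\ge y_n+2t$, so
$$z=0\quad\text{on }Z_0:=(y'+sE)\times[y_n-w,y_n+w].$$
The cylinder $Z:=B'(y',10s)\times(y_n-w,y_n+w)$ lies in $B(y,\ell/72)$ if $C_0\ge800$. Consider
$$\varphi:=\frac18\psi_E^-\Big(\frac{x'-y'}s\Big)-\frac{(x_n-y_n)^2}{w^2}-C\,\frac{100s^2-|x'-y'|^2}{w^2},$$
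with $C=C(n,K)$ so large that $\M^+(D^2(P-\varphi))<0$ in $Z\setminus Z_0$. We have $\varphi\le0$ on $\p Z$ and $\varphi\le1/8$ on $Z_0$. By \eqref{P}, $z\le P-\varphi$ on $\p Z\cup Z_0$, and hence in $Z$. At $y$ this says $\varphi(y)\le0$, and by \eqref{sw}
$$\cp^-(E)\le C(s/w)^2\le Cc_2^{2+\sigma}\rho^\sigma.$$
By $(P_\sigma)$, $\cp^+(E)$ is as small as we wish if $c_2$ is small. In view of \eqref{c1} we can fix $c_2$ so that $\Psi(x):=\psi_E^+((x'-y')/s)$ satisfies $\inf_{\frac12B}\Psi\le\eta_0$. In $B\cap\{\Psi<1\}$ the function $u$ is a solution, and $\Psi$ is $C^2$ with $\M^+(D^2\Psi)=0$. So $au+\Psi$ is a supersolution there, and Claim 2 is proved.

\smallskip

Now assume that $\bar y=y+4t_0e_n\in G$ for some $t_0\ge w$. Then $t_0\le\ell/4\le1/8$. Let $\hat s(t)$ be the largest number $2^j$, $j\in\mathbb Z$, not exceeding $s(t)$. We join $t=t_0$ to $t=1/8$ by a chain of balls $B(y+4te_n,\hat s(t))$. At each step we either raise the center by at most a quarter of the radius or, at a jump of $\hat s$, double the radius. The number of steps is at most
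$$C\int_w^{1/8}\frac{dt}{s(t)}+C\log\frac1{r(w)}\le\frac C{C_1}N(w).$$
By Claim 2, if $B,\tilde B$ are consecutive balls, the medians of $u$ on $\frac14B$ and $\frac14\tilde B$ are within a factor $e^b$ of each other. On the last ball \eqref{top} holds. Therefore, for $C_1$ large, a median of $u$ on $B(\bar y,\hat s(t_0)/4)$ lies in $[e^{-N(w)},e^{N(w)}]$. By hypothesis $z$ vanishes on half of this ball. Its radius is at most $\max\{c_1t_0,w\}\le c_1\ell$ if $C_0\ge1/c_1$. This contradicts Claim 1 at $\bar y$, and \eqref{half} follows.

\medskip

\textit{Step 2.} We show that $u,v\le C$ in $D_{3/4}$.

Let $N_k:=N(2^{-k})\ge k$ and $\delta_k:=C_02^{-k}\lceil3N_{k+1}\rceil$. By \eqref{Nint} we can fix a large universal $k_0$ with $\sum_{k\ge k_0}\delta_k\le1/8$. If $z$ is as in Step 1 with $w=2^{-k}$, $k\ge k_0$, then iterating \eqref{half} gives
\begin{equation}\label{dec}
\sup_{D_{R-\delta_k}}z\le e^{-2N_{k+1}}\sup_{D_R}z.
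\end{equation}
Let $V(R):=\sup_{D_R}v$. With $z=(v-e^{N_k})^+$ we find
$$V(R)\le e^{N_k}+e^{-2N_{k+1}}V(R+\delta_k)\qquad\text{if }R+\delta_k\le7/8.$$
Thus $V(R)\ge2e^{N_k}$ implies $V(R+\delta_k)\ge2e^{N_{k+1}}$. Since $V(7/8)$ is finite, we must have $V(3/4)<2e^{N_{k_0}}$. The same argument applies to $u$.

\medskip

\textit{Step 3.} We show that $v\le Cu$ in $\mathcal C_{1/2}$.

Set $C_*:=2e^{3N_{k_0}}$, $R_{k_0}:=3/4$, $Q_{k_0}:=0$, and
$$R_{k+1}:=R_k-\delta_k,\qquad Q_{k+1}:=Q_k+C_*e^{-N_k}.$$
We claim that
\begin{equation}\label{ind}
v\le Q_ku+C_*e^{-2N_k}\quad\text{in }D_{R_k}.
\end{equation}
For $k=k_0$ this is Step 2. If \eqref{ind} holds for $k$, then in $D_{R_k}$
$$z:=(v-Q_{k+1}u)^+\le C_*e^{-N_k}(e^{-N_k}-u)^+.$$
So $z\le C_*$ and $\{z>0\}\subset\{u<e^{-N_k}\}$, and \eqref{dec} gives \eqref{ind} for $k+1$. Since $R_k\ge5/8$ and the $Q_k$ are universally bounded, we conclude by letting $k\to\infty$. Exchanging $u$ and $v$ gives \eqref{BH}. \qed

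\section{Proof of Theorem \ref{neg}}

The boundary will carry a forest of thin vertical spikes. Inside a horizontal tube the operator hardly sees the spikes, while around the tube it sees them at full strength. A solution can then be large all along the tube and small outside it. The idea of using non-divergence coefficients to change the effect of thin parts of the boundary goes back to \cite{BB2}.

In this section constants depend on $n,K,\eta$, and $o(1)$ refers to $M\to\infty$, uniformly in $m$.

\medskip

\textit{Step 1.} We construct $g$ and $\mathcal L$.

We build one tube for each large $M=2^i$. Let $E_m$ be the $\rho_m$-set associated with $(h_m,N_m)$, and put
$$R_m:=h_m/100,\qquad s_m:=M^{1/4}h_m/N_m,\qquad\delta:=M^{-1/2},$$
so that
\begin{equation}\label{ratio}
\delta R_m/s_m\ge M^{1/4}m/100.
\end{equation}
Let $y_1:=e_2/M$, $y_{m+1}:=y_m+(R_m/8)e_1$, and $\B_m:=B(y_m,R_m)$. We stop at the first index $m_0$ with $y_{m_0}\cdot e_1\ge2$, which exists by \eqref{seq}. Set
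$$U_t:=\bigcup_m(1+t)\B_m.$$
The balls $6\B_m$ lie in $\{x_2>0\}$, and those of different tubes are disjoint. Two indices $j,m$ of the same tube are \emph{neighbors} if $6\B_j$ meets $6\B_m$. In this case \eqref{seq} gives $|j-m|<200$, $h_j/h_m=1+o(1)$, and $c\le s_j/s_m\le C$.

Among the balls $B'(p,11s_m)$, with $m\le m_0$ and $p$ in the projection of $4\B_m$, choose a maximal disjoint family. We call its members \emph{cells}, and $m$ the index of the cell. For each cell let
$$E_p^{(j)}:=p+s_mE_m^{(j)},\qquad g_p(x'):=\frac{h_m}2-\omega\big(\dist(x',E_p^{(2)})\big).$$
By admissibility $\omega(\rho_ms_m)\ge h_m$, so $g_p\le-h_m/2$ outside $E_p^{(3)}$. We define $g$ as the supremum of $-\omega(x_2^+)$ and of the $g_p$, over all cells of all tubes. It has modulus $\omega$ by subadditivity, and $g=0$ on $\{x_2\le0\}$. Let
$$\Omega:=\{|x'|<4,\ g(x')<x_n<3\}.$$
The supremum is attained at each $x'$, because $\limsup g_p(x')\le-\omega(x_2^+)$ as $M\to\infty$. Hence each point of $\Gamma$ belongs to a closed solid cylinder or quarter space contained in $\{h_\Gamma\le0\}$. In particular $\Omega$ has an exterior cone at every boundary point.

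We claim that in $5\B_m$
\begin{equation}\label{spikes}
\bigcup_pE_p^{(2)}\times\R\ \subset\ \R^n\setminus\Omega\ \subset\ \bigcup_pE_p^{(3)}\times\R.
\end{equation}
Let $x\in5\B_m$, so that $|x_n|<h_m/20$. If the index $j$ of a cell is a neighbor of $m$, then $g_p>x_n$ on $E_p^{(2)}$ and $g_p<x_n$ outside $E_p^{(3)}$. For any other cell, $\dist(x',E_p^{(2)})\ge\max\{R_m,\rho_js_j\}$. Since $\omega(R_m)\ge h_m$, this gives $g_p(x')\le-h_m/2$. Finally $-\omega(x_2^+)\le-h_m$, and \eqref{spikes} follows.

Write $\psi_m^\pm:=\psi_{E_m}^\pm$. By continuity of $D^2\psi_m^\pm$ and a partition of unity, there are smooth $d\times d$ matrices $I\le A_m^\pm\le KI$, equal to $I$ outside a compact subset of $B'_{11}$, with
\begin{equation}\label{Apm}
|\tr(A_m^\pm D^2\psi_m^\pm)|\le N_m^{-2}\quad\text{in }B'_{10}\setminus E_m^{(2)}.
\end{equation}
Let $0\le\chi\le1$ be smooth, with $\chi=1$ in $U_0$ and $\chi=0$ outside $U_\delta$. In the column over a cell of index $m$, for $|x_n|\le1/M$, we set
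$$A(x):=\begin{pmatrix}\chi A_m^-+(1-\chi)A_m^+&0\\0&1\end{pmatrix},$$
with $A_m^\pm$ evaluated at $(x'-p)/s_m$. We interpolate smoothly to $A=I$ for $|x_n|\ge2/M$, and take $A=I$ outside the columns. Then $A$ is smooth away from the $x_1$-axis, which lies in $\Gamma$.

\medskip

\textit{Step 2.} We construct a solution $v$ which propagates along a given tube.

Let $\zeta$ be a cutoff equal to $1$ in $B_6'$ and supported in $B_7'$. In $\B_m$ consider
$$\Psi:=C\sum_p(\zeta\psi_j^-)\Big(\frac{x'-p}{s_j}\Big)+C'M^{-1/2}\Big(1-\frac{|x-y_m|^2}{R_m^2}\Big),$$
where $j$ is the index of the cell centered at $p$. By \eqref{c1} and \eqref{spikes}, $\Psi\ge1$ in $\B_m\setminus\Omega$ if $C$ is large. The terms of the sum have disjoint supports. By \eqref{c2} and \eqref{Apm}, $\mathcal L$ applied to each of them is at most
$$CN_j^{-2}s_j^{-2}=CM^{-1/2}h_j^{-2}\qquad\text{in }\B_m\cap\Omega.$$
Thus $\mathcal L\Psi\le0$ in $\B_m\cap\Omega$ for $C'$ large. The sum vanishes over the boundaries of the cells, so $\inf_{\frac12\B_m}\Psi=o(1)$.

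Theorem \ref{WH}, applied to $\min\{\Psi,1\}$, shows that $|\B_m\setminus\Omega|=o(1)|\B_m|$. So there is a finite union $F$ of closed cubes in $\Omega\cap\frac14\B_{m_0}$ which fills more than half of $\frac14\B_{m_0}$. Let $v$ solve
$$\mathcal Lv=0\ \text{ in }\Omega\setminus F,\qquad v=1\ \text{ on }F,\qquad v=0\ \text{ outside }\Omega.$$
A continuous solution exists since $A$ is continuous in $\Omega$ and the exterior cone condition holds \cite[Theorem 9.30]{GT}. We have $0\le v\le1$. Moreover $v$ is a subsolution in $\R^n\setminus F$, and $\mathcal Lv\le0$ in $\Omega$ in the viscosity sense. Hence Lemma \ref{cross} applies to $v$ in each $\B_m$, for any fixed $\theta$, once $M$ is large. If $\mu_m$ is a median of $v$ on $\frac14\B_m$, we obtain
\begin{equation}\label{med}
\mu_1\ge e^{-bm}\mu_m\quad\text{for all }m,\qquad\mu_{m_0}=1.
\end{equation}

\medskip

\textit{Step 3.} We show that $v$ decays away from the tube:
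\begin{equation}\label{kill}
v(x)\le Ce^{-cM^{1/4}m}\sup_{4\B_m}v\qquad\text{for }x\in\overline{2\B_m}\setminus U_{3\delta}.
\end{equation}

In $B:=B(x,\delta R_m)$ we have $\chi=0$. By \eqref{ratio} and iteration, it suffices to prove that
\begin{equation}\label{one}
v(y)\le(1-c)\sup_{B(y,Cs_m)}v\qquad\text{whenever }B(y,Cs_m)\subset B.
\end{equation}
By maximality there is a cell, whose index $j$ is a neighbor of $m$, with $|p-y'|\le11(s_m+s_j)$. We move the origin to $(p,y_n)$, dilate by $1/s_j$, and normalize the supremum in \eqref{one} to be $1$. With $H^2:=450/\eta$, let
$$\varphi:=1-\psi_j^+(x')+\frac{x_n^2+200-2|x'|^2}{H^2}\qquad\text{in }Z:=B'_{10}\times(-H,H).$$
Then $\varphi\ge0$ in $Z$ and $\varphi\ge1$ on $\p Z$. By \eqref{spikes} and \eqref{Apm}, $\mathcal L\varphi\le N_j^{-2}+(2-4d)H^{-2}\le0$ in $Z\cap\Omega$. Therefore $v\le\varphi\le1-\eta/2$ in $B(0,5)$. Now \eqref{one} follows from Theorem \ref{WH} applied to $1-v$.

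\medskip

\textit{Step 4.} We show that $v(e_n/2)=o(1)\mu_1$.

Let
$$a_m:=\sup_{2\B_m}v,\qquad a:=\max_me^{-bm}a_m,\qquad\tau:=\sup_{\R^n\setminus U_{3\delta}}v.$$
In $4\B_m$ we have $v\le\tau+Ce^{bm}a$. By the maximum principle, $\tau$ is attained in $\overline{U_1}\setminus U_{3\delta}$. Thus \eqref{kill} gives $\tau\le o(1)(\tau+a)$, and
$$v(e_n/2)\le\tau=o(1)a.$$
It remains to prove $a\le C\mu_1$. Let $m$ realize the maximum in the definition of $a$.

If $F$ meets $4\B_m$, then $a\le e^{-bm}\le Ce^{-bm_0}\le C\mu_1$ by \eqref{med}. Otherwise $v$ is a subsolution in $4\B_m$, bounded there by $Ca_m$. By the second part of Theorem \ref{WH}, $v\ge ca_m$ on a subset of $4\B_m$ of measure $c|\B_m|$. This subset lies in $U_{3\delta}$, because $\tau=o(1)a_m$. Also $|4\B_m\cap U_{3\delta}\setminus U_0|\le C\delta|\B_m|$. Hence $v\ge ca_m$ on a fixed fraction of $\B_j$, for some neighbor $j$ of $m$. Lemma \ref{cross}(i) gives $\mu_j\ge ca_m$, and \eqref{med} gives $\mu_1\ge ca$.

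\medskip

To conclude, note that $v\ge\mu_1>0$ at some point of $\B_1\cap\Omega$. For any given $r$, this point lies in $\mathcal C_r$ when $M$ is large. Since $\mathcal C_1\subset\Omega\setminus F$, the function $v_i:=v/v(e_n/2)$ is a positive solution in $\mathcal C_1$, and $\sup_{\mathcal C_r}v_i\to\infty$. Each $v_i$ is bounded, so we may take any one of them as $u$. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}

In this section all functions are defined in $\R^d$, and we write $x$ for $x'$. If $K=1$ then $\cp^+=\cp^-$, so $\sigma_*=0$. In Subsections 5.1--5.3 we assume $K>1$.

\subsection{Radial barriers.} Let
$$\gamma:=(d-1)K-1>0,\qquad\gamma':=\frac{d-1}K-1.$$
We have $\M^-(D^2|x|^{-\gamma})=0$. If $k$ is one of the centers of a $\rho$-set $E$, then $\psi_E^-\ge\rho^\gamma(|x-k|^{-\gamma}-9^{-\gamma})$ for $\rho\le|x-k|\le9$. Hence $\cp^-(E)\ge c\rho^\gamma$, and
\begin{equation}\label{Pg}
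(P_\gamma)\text{ holds.}
\end{equation}

\begin{lem}\label{ex}
There are $\eta,C>0$ such that for all small $\rho$ there is a $\rho$-set $E$ with $\cp^+(E)\ge\eta$ and
$$\cp^-(E)\le\begin{cases}C\rho^\gamma&\text{if }K>d-1,\\ C\rho^\gamma|\log\rho|^{1+\gamma/2}&\text{if }K=d-1,\\ C\rho^{\sigma_0}&\text{if }K<d-1,\end{cases}$$
where
$$\sigma_0:=\frac{2(\gamma-\gamma')}{\gamma'+2}=\frac{2(d-1)(K^2-1)}{d-1+K}.$$
\end{lem}

\begin{proof}
If $K>d-1$, then $-1<\gamma'<0$ and we take $E=\overline{B'_\rho}$. By comparison, $\psi_E^+\ge1-(|x|/10)^{-\gamma'}$ and $\psi_E^-\le(\rho/|x|)^\gamma$.

If $K\le d-1$, let $\Phi(t):=t^{-\gamma'}$, or $\Phi(t):=-\log t$ when $\gamma'=0$. Then $\M^+(D^2\Phi(|x|))=0$. Define $s$ by $\Phi(\rho/s)=s^{-2}$, so that $\rho\ll s\ll1$. Let $E$ be the $\rho$-set with centers $k\in s\mathbb Z^d\cap\overline{B_1'}$. If $\zeta$ is a cutoff equal to $1$ in $B'_{1/4}$ and supported in $B'_{1/2}$, then
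$$\sum_k\frac{\rho^\gamma}{|x-k|^\gamma}\,\zeta\Big(\frac{x-k}s\Big)+C\rho^\gamma s^{-\gamma-2}(100-|x|^2)$$
is a supersolution outside $E$. Hence $\cp^-(E)\le C\rho^\gamma s^{-\gamma-2}$. This is the stated bound, since $s=\rho^{\gamma'/(\gamma'+2)}$ if $\gamma'>0$, and $s^{-2}\le|\log\rho|$ if $\gamma'=0$.

For small $\epsilon>0$, let $m$ be the minimum of $\psi_E^++\epsilon|x|^2$ on $\overline{B_1'}$, attained at $y$. Suppose $m<\epsilon/4$. Then $|y|<1/2$ and $y\notin E$. Let $k$ be a center with $|y-k|\le s\sqrt d/2$. In the annulus $\rho<|x-k|<s\sqrt d$, the comparison principle for $\M^+$ gives
$$\psi_E^++\epsilon|x|^2-m\ge\frac12\,\frac{\Phi(|x-k|/s)-\Phi(\sqrt d)}{\Phi(\rho/s)-\Phi(\sqrt d)}-2\epsilon(ds^2-|x-k|^2).$$
At $y$ we get $0\ge cs^2-2\epsilon ds^2$, which is false for $\epsilon=\epsilon(n,K)$ small. Thus $\psi_E^+\ge\epsilon/8$ in $B'_{1/4}$, and $\cp^+(E)\ge\eta$ by Theorem \ref{WH}.
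\end{proof}

Together with \eqref{Pg}, this gives
\begin{equation}\label{s1}
\sigma_*=\gamma\ \text{ if }K\ge d-1,\qquad\sigma_0\le\sigma_*\le\gamma\ \text{ if }K<d-1.
\end{equation}

\subsection{Small ellipticity ratios.} Here we compare both capacities with Lebesgue measure. We slide paraboloids, as in \cite{M}, and integrate the area formula over their openings. This device is due to Nascimento and Teixeira \cite{NT} for exponents $p<1$, and the exponent $3/(2K+1)$ below is their sharp $W^{2,\epsilon}$ exponent in $\R^3$. For $p>1$ an inequality of the same type appears in the work of Chen, Trudinger and Wang \cite{CTW} on Pucci's conjecture. We prove the versions that we need.

Let $S_j(X)$ be the $j$-th elementary symmetric function of the eigenvalues of $X$, with $S_0=1$, and set
$$F_p(X):=\sum_{j=0}^d\frac{S_j(X)}{j-p},\qquad p\in(0,2),\ p\ne1.$$
For $p<1$, $F_p$ is strictly increasing in each eigenvalue $\xi_i$ on $\{X\ge-I\}$, because
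\begin{equation}\label{mon}
\p_{\xi_i}F_p=\int_0^1t^{-p}\prod_{j\ne i}(1+t\xi_j)\,dt>0.
\end{equation}

\begin{lem}\label{area}
Let $B=B'_{10}$ and $0\le\varphi\in C^2(\overline B)$, with $\varphi=0$ on $\p B$. Given $\tau>0$, let $T(x)$ be the least $t\ge\tau$ such that
$$\varphi(y)\ge\varphi(x)+\nabla\varphi(x)\cdot(y-x)-\frac t2|y-x|^2\quad\text{for all }y\in\overline B.$$
Then $D^2\varphi\ge-TI$ and
$$\int_BT^pF_p(D^2\varphi/T)\ge-\frac{\tau^p}p|B|-\frac{\tau^{p-1}}{p-1}\int_B\Delta\varphi.$$
\end{lem}

\begin{proof}
The first assertion is clear, and $T$ is bounded. Fix $t\ge\tau$. For $y\in B$, let $x$ minimize $\varphi+\frac t2|\cdot-y|^2$ on $\overline B$. If $x\in B$, then $T(x)\le t$ and $y=x+\nabla\varphi(x)/t$. If $x\in\p B$, then $y$ lies on the radius ending at $x$, and $|y-x|\le|\nabla\varphi(x)|/t$. The points $y$ of the second kind have measure at most $t^{-1}\int_{\p B}|\nabla\varphi|=-t^{-1}\int_B\Delta\varphi$. By the area formula,
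$$\int_B\Big(\mathbf 1_{\{T\le t\}}\det(I+D^2\varphi/t)-1-\Delta\varphi/t\Big)dx\ge0.$$
The integrand is $O(t^{-2})$ for large $t$. We expand the determinant, multiply by $t^{p-1}$ and integrate over $t\in(\tau,\infty)$.
\end{proof}

\begin{prop}\label{pq}
Let $\Sigma^\pm:=\{X\ge-I,\ \M^\pm(X)=0\}$ and $0<q<1<p<2$. If $F_p<0$ on $\Sigma^+$ and $F_q<0$ on $\Sigma^-$, then $\sigma_*\le2p/q-2$.
\end{prop}

\begin{proof}
\textit{Step 1.} We show that every $\rho$-set satisfies
\begin{equation}\label{up}
\cp^+(E)\le C\rho^{-2}|E|^{1/p}.
\end{equation}
Let $0\le f\le1$ be smooth, equal to $1$ on $E^{(2)}$ and supported in $E^{(3)}$. Let $\varphi\in C^2(\overline B)$ solve $\M^+(D^2\varphi)=-f$, with $\varphi=0$ on $\p B$. Then $\varphi\ge0$, and a quadratic barrier gives $\varphi\ge c\rho^2$ on $E$. Hence $\psi_E^+\le C\rho^{-2}\varphi$.

By compactness, $F_p(X)\le-c+C|\M^+(X)|^p$ on $\{X\ge-I,\ \M^+(X)\le0\}$. Also $|D^2\varphi|\le CT$. Letting $\tau\to0$ in Lemma \ref{area}, we find
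$$\int_B|D^2\varphi|^p\le C\int_Bf^p\le C|E^{(3)}|\le C|E|,$$
where the last step is Vitali's covering lemma. Since $\|\varphi\|_{L^1}\le C\|\Delta\varphi\|_{L^1}$, \eqref{up} follows.

\smallskip

\textit{Step 2.} Let $E$ be a $\rho$-set, $\psi:=\psi_E^-$ and $a:=\cp^-(E)$. We cover $E$ by sets whose measure is controlled by $a$.

We may assume that $a$ is small. Let $R_j:=2^j\rho$, and let $J$ be the first index with $R_J\ge1/2$. For a center $k$ of $E$, let $m_j(k)$ be the infimum of $\psi$ on $B'(k,R_j)$. Then $m_0(k)=1$, and $m_J(k)\le1/2$ by \eqref{c1}. So there are integers $0\le j<J$ and $1\le l\le4J$ with
$$m_j(k)\ge\frac l{4J},\qquad m_{j+1}(k)\le\frac{l-1}{4J}.$$
Let $E_{j,l}$ be the $R_j$-set with the centers $k$ which satisfy these inequalities, whenever there are any. These sets cover $E$.

Let $H$ be smooth, concave and nondecreasing, with $H(t)=t$ for $4Jt\le l-\frac12$, and $H$ constant for $4Jt\ge l-\frac14$. Then $\varphi:=H(\psi)/a$ is a supersolution of class $C^2(\overline B)$. By \eqref{c2}, $|\int_B\Delta\varphi|\le C$. By \eqref{mon} and compactness, $F_q\le-c$ on $\{X\ge-I,\ \M^-(X)\le0\}$. Thus Lemma \ref{area}, with $\tau=1$, gives $\int_BT^q\le C$.

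If $x\in E_{j,l}$, then $\nabla\varphi(x)=0$, and $\varphi\le\varphi(x)-1/(8Ja)$ at some point within distance $3R_j$ of $x$. Hence $T(x)\ge c/(JaR_j^2)$, and
$$|E_{j,l}|\le C(JaR_j^2)^q.$$
Since $\M^+$ is subadditive, $\psi_E^+\le\sum\psi^+_{E_{j,l}}$. By \eqref{c2} and \eqref{up},
$$\cp^+(E)\le C\sum_{j,l}R_j^{-2}(JaR_j^2)^{q/p}\le CJ^3a^{q/p}\rho^{2q/p-2}.$$
As $J\le\log_2(1/\rho)$, property $(P_\sigma)$ holds for every $\sigma>2p/q-2$.
\end{proof}

\begin{cor}\label{small}
We have $\sigma_*\le C(n)(K-1)$. If $d=3$ and $K<2$, then $\sigma_*=\sigma_0$.
\end{cor}

\begin{proof}
Write $F_p(X)=\tr X/(1-p)+G_p(X)$. If $X\ge-I$ and $\tr X=0$, the arithmetic-geometric mean inequality gives
$$G_1(X)=-1+\int_0^1\frac{\det(I+tX)-1}{t^2}\,dt\le-1.$$
By continuity $G_p\le-1/2$ on $\Sigma^\pm$ when $p$ and $K$ are near $1$. Also $|\tr X|\le d(K-1)$ on $\Sigma^\pm$. So for $K$ near $1$, Proposition \ref{pq} applies with $p,q=1\pm3d(K-1)$ and gives the first assertion. For the other $K$ it follows from $\sigma_*\le\gamma$.

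Now let $d=3$. We claim that for $1/2\le k\le2$, $k\ne1$, and $p=3/(2k+1)$,
\begin{equation}\label{alg}
F_p(X)\le0\qquad\text{if }X\ge-I\text{ and }\tr X^+=k\tr X^-.
\end{equation}
Here $X^\pm\ge0$ are the positive and negative parts of $X$. With $m:=\tr X^-$, which we may assume positive,
$$\mathcal G:=\frac{F_p(X)}{2k+1}=-\frac13+\frac m2+\frac{S_2}{4k-1}+\frac{S_3}{6k}.$$
If the eigenvalues are $-a,-b,km$ with $a,b\in[0,1]$, then $\mathcal G$ is increasing in $ab\le m^2/4$. Hence $\mathcal G\le(m-2)^3/24\le0$.

Otherwise the eigenvalues are $-m,a,b$ with $a,b\ge0$ and $m\le1$. For $t\ge m$,
$$\frac d{dt}\big(t^pF_p(X/t)\big)=-t^{p-1}\det(I+X/t)\le0,$$
so it suffices to treat $m=1$. Then $\mathcal G$ is increasing in $ab\le k^2/4$, and
$$\mathcal G\le-\frac{(4-k)(2k+1)}{24(4k-1)}\le0.$$
This proves \eqref{alg}.

Fix $K<K'<2$. The values $k=K'$ and $k=1/K'$ correspond to the exponents
$$q=\frac3{2K'+1},\qquad p=\frac{3K'}{K'+2}.$$
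Both $F_q$ and $F_p$ are negative at $0$. If $0\ne X\in\Sigma^-$, we multiply its positive eigenvalues by $K'/K$, and \eqref{mon}, \eqref{alg} give $F_q(X)<0$. If $0\ne X\in\Sigma^+$, we decrease its positive eigenvalues until they are multiplied by $K/K'$. This strictly increases $F_p$. Indeed, if $\xi_1>0$, then $\xi_2+\xi_3\le\tr X\le0$ and $\xi_2\xi_3\le|\xi_2+\xi_3|$, so
$$\p_{\xi_1}F_p=\frac1{1-p}+\frac{\xi_2+\xi_3}{2-p}+\frac{\xi_2\xi_3}{3-p}<0.$$
Hence $F_p(X)<0$ by \eqref{alg}. Proposition \ref{pq} gives $\sigma_*\le4(K'^2-1)/(K'+2)$. We let $K'\to K$ and use \eqref{s1}.
\end{proof}

\subsection{High dimensions.} The exponent $\sigma_0$ stays below $2(K^2-1)$ as $d\to\infty$. A Cantor set does much better than a lattice of balls.

\begin{prop}\label{high}
If $d$ is large depending on $K$, then $\sigma_*\ge c(K)\,d/\log d$.
\end{prop}

\begin{proof}
Unless indicated, constants depend only on $K$. Let $f_0$ be the periodic $C^2$ function made of positive arcs of $\sqrt K\sin(t/\sqrt K)$ alternating with negative arcs of $\sin t$. It has positive mean and $|f_0'|\le1$. Also $af_0''=-f_0$, where $a=K$ on $\{f_0>0\}$ and $a=1$ elsewhere. For small $\epsilon$ let $f:=\exp(\epsilon f_0-K\epsilon^2)$, and rescale $f$ and $a$ to have period $1$. Then, for some $\mu>0$,
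$$af''\le-\mu f\log f,\qquad\beta:=\int_0^1\log f>0.$$

Fix disjoint sets $I_0,I_1\subset\{1,\dots,d\}$, each with $m:=\lfloor d/2\rfloor$ elements. Let $\nu:=d^5$ and, for $e\in\{0,1\}$,
$$\chi_e(x):=\prod_{i\in I_e}f(\nu x_i).$$
Choose an integer $3\le l\le Cd$ with $\chi_e\le\exp(l-2)$. Let $\zeta\in C_c^\infty(0,1)$ be a cutoff equal to $1$ on $[d^{-2},1-d^{-2}]$, with $|\zeta'|^2+|\zeta''|\le Cd^4$. Set
$$Z(x):=\prod_{i=1}^d\zeta(x_i),\qquad\theta_e:=Z^l\chi_e.$$
We call a diagonal matrix $I\le A\le KI$ \emph{adapted} to $\theta_e$ at $x$ if $A_{ii}=a(\nu x_i)$ for $i\in I_e$. Considering separately the points where $Z\ge\exp(-1)$ and the others, we see that $Z^{l-2}\chi_e\le C(\theta_e+1)$. Hence, for adapted $A$ and large $d$,
$$\tr(AD^2\theta_e)\le-\mu\nu^2\theta_e\log\chi_e+Cd^9(\theta_e+1)\le\nu^2\big(\theta_e(1-\mu\log\chi_e)+1\big)\le C\nu^2.$$

Let $b:=d^7$ and $T:=\exp(4\beta m/5)$. Divide $[0,1]^d$ into cubes of side $1/b$. Such a cube is \emph{good} for $e$ if $Z=1$ and $T\le\chi_e\le T^{3/2}$ on it. The function $\log\chi_e$ is a sum of $m$ independent bounded variables with mean $\beta$, and it oscillates by at most $C/d$ on each cube. By Chebyshev's inequality, at least half of the cubes are good when $d$ is large. On a good cube,
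$$\tr(AD^2\theta_e)\le\begin{cases}-\nu^2T&\text{if $A$ is adapted,}\\ Cd\nu^2T^{3/2}&\text{for every diagonal }I\le A\le KI.\end{cases}$$

Generation $0$ consists of the cube $[0,1]^d$. If $Q=x_Q+b^{-j}[0,1]^d$ is in generation $j$, its children are the images in $Q$ of the cubes which are good for $j\bmod2$. With $t:=T^{3/4}$, set
$$U_k(x):=\sum_{j=0}^kt^jb^{-2j}\sum_{Q\text{ in generation }j}\theta_{j\bmod2}\big(b^j(x-x_Q)\big).$$
Given $x\in[0,1]^d$, let $J\le k$ be the last generation which contains it. If $J\ge1$, we can choose $A$ adapted to the terms of both generations $J$ and $J-1$, because $I_0\cap I_1=\emptyset$. Then
$$\tr(AD^2U_k(x))\le\nu^2\big(Ct^J-t^{J-1}T+Cd\,t^{J-2}T^{3/2}\big)\le0$$
for large $d$. Thus $\M^-(D^2U_k)\le C\nu^2$ everywhere. Moreover $U_k\ge0$, and $U_k\ge(t/b^2)^k$ on generation $k+1$.

We shrink the construction by the factor $\sqrt d$, so that it lies in $\overline{B_1'}$. Let $E_k$ be the union of the balls inscribed in the cubes of generation $k+1$. It is a $\rho_k$-set with $\rho_k=c(d)b^{-k}$. Comparison with $U_k+C(d,K)(100-|x|^2)$ gives
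$$\cp^-(E_k)\le C(d,K)(b^2/t)^k\le C(d,K)\,\rho_k^{\log t/\log b-2}.$$
On the other hand, splitting mass equally among children defines a probability measure on the limit set. It gives mass at most $(2b^{-d})^j\le b^{-j(d-1)}$ to each cube of generation $j$. Its Green potential $V$ for the Laplacian in $B'_{10}$ is therefore bounded. The function $\psi_{E_k}^+$ is superharmonic, and by Theorem \ref{WH} it is at least $c(d,K)$ near the limit set. So $\psi_{E_k}^+\ge c(d,K)V$, and $\cp^+(E_k)$ is bounded below independently of $k$. We conclude that $\sigma_*\ge\log t/\log b-2\ge c\,d/\log d$.
\end{proof}

\subsection{Conclusion.} We first prove the opening statement of Theorem \ref{T1}, with
\begin{equation}\label{char}
\alpha_*:=\frac{\sigma_*}{2\sigma_*+2}<\frac12.
\end{equation}
For $\sigma>0$ let $\kappa=\sigma/(\sigma+2)$ and $\alpha_\sigma:=\sigma/(2\sigma+2)=\kappa/(1+\kappa)$. For $\omega=Lt^\alpha$, condition \eqref{int} means $\alpha>\alpha_\sigma$. So Boundary Harnack holds for $\alpha>\alpha_*$, by Theorem \ref{pos}.

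If $0<\alpha<\alpha_*$, then $\alpha=\alpha_\sigma$ for some $\sigma$ for which $(P_\sigma)$ fails. Thus there are $\eta>0$ and $\rho_k$-sets $E_k$ with $\cp^+(E_k)\ge\eta$ and $\cp^-(E_k)\le k^{-2}\rho_k^\sigma$. The pair
$$N:=k\rho_k^{-\sigma/2},\qquad h:=L^{1+\kappa}(\rho_k/N)^\kappa$$
is admissible. As $k\to\infty$ we have $h\to0$ and $Nh=L^{1+\kappa}k^{1-\kappa}\to\infty$. For $k$ large, this pair repeated $\lceil M/h\rceil$ times satisfies \eqref{seq}. By Theorem \ref{neg}, Boundary Harnack fails.

Parts (i), (ii) and (iv) now follow from \eqref{char}, \eqref{s1}, Corollary \ref{small} and Proposition \ref{high}.

\medskip

It remains to prove Theorem \ref{T2} and part (iii). Let $\kappa:=\sigma_*/(\sigma_*+2)$. By Fubini's theorem,
$$\int_0^{\omega(1)}t^\kappa\big(\omega^{-1}(t)^{-\kappa}-1\big)dt=\frac\kappa{1+\kappa}\int_0^1\frac{\omega(s)^{1+\kappa}}{s^{\kappa}}\,\frac{ds}s,$$
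so \eqref{dini} and \eqref{int} are equivalent. The sufficiency in Theorem \ref{T2} follows from \eqref{Pg}, \eqref{s1} and Theorem \ref{pos}.

For the negative statements, let $\beta:=1/2$ if $K=n-2$, and $\beta:=0$ otherwise. In all the cases of (iii), Lemma \ref{ex} provides for each large $N$ a $\rho$-set $E$ with
$$\cp^+(E)\ge\eta,\qquad\cp^-(E)\le N^{-2},\qquad N/\rho=S(N):=C\big(N(\log N)^\beta\big)^{1/\kappa}.$$
Since $\omega(t)/\sqrt t$ is nonincreasing, $\omega$ is subadditive and $h^2/\omega^{-1}(h)$ is nonincreasing in $h$. Hence the equation
$$h/\omega^{-1}(h)=S(N)$$
defines a function $h(N)$ which decreases to $0$, with $S(N)h(N)$ nondecreasing. The pairs $(h(N),N)$ are admissible, and $h(N+M)/h(N)\to1$ as $N\to\infty$. Suppose that
\begin{equation}\label{div}
\int^\infty h(N)\,dN=\infty.
\end{equation}
Then $N_m:=M(m+m_1)$ and $h_m:=h(N_m)$ satisfy \eqref{seq}, provided $m_1$ is large and we take enough terms. So Boundary Harnack fails.

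If $\beta=0$, then $h(N)$ is the inverse of a multiple of the integrand in \eqref{int}. Thus \eqref{div} holds exactly when \eqref{int} fails. This proves Theorem \ref{T2}, and (iii) for $K\ne n-2$. If $\beta=1/2$ and $\omega=Lt^{\alpha_*}$, then $h(N)=c/(N\sqrt{\log N})$, and \eqref{div} holds again. \qed

\section{A further extension}

Since $\alpha_*\to0$ as $K\to1$, no restriction on the exponent is needed when the coefficients are continuous up to the boundary.

\begin{cor}
Let $g\in C^{0,\alpha}$ for some $\alpha>0$, and let $A$ be uniformly elliptic and continuous in $\overline{\mathcal C_1}$. Then \eqref{BH} holds with $C$ depending only on $g$ and $A$.
\end{cor}

\begin{proof}
Choose $K>1$ with $\alpha_*(n,K)<\alpha$, and let $x_0\in\Gamma$ with $|x_0'|\le1/2$. There is a linear change of variables which takes $A(x_0)$ to $I$ and $e_n$ to a positive multiple of $e_n$. It takes $\Gamma$ to a $C^{0,\alpha}$ graph. In a small neighborhood of $x_0$ the new ellipticity ratio is at most $K$. After a dilation, Theorem \ref{T1} and the interior Harnack inequality give $C^{-1}\le u/v\le C$ near $x_0$. Finitely many such neighborhoods cover $\Gamma\cap\overline{\mathcal C_{1/2}}$, and the interior Harnack inequality applies in the rest of $\mathcal C_{1/2}$.
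\end{proof}

\begin{thebibliography}{9999}

\bibitem[A1]{A1} Aikawa H., {\it Extended Harnack inequalities with exceptional sets and a boundary Harnack principle}, J. Anal. Math. 124 (2014), 83--116.

\bibitem[A2]{A2} Aikawa H., {\it Intrinsic ultracontractivity via capacitary width}, Rev. Mat. Iberoam. 31 (2015), 1041--1106.

\bibitem[A3]{A3} Aikawa H., {\it Construction of a domain that fails the global boundary Harnack principle via the Helmholtz equation}, J. Lond. Math. Soc. (2) 93 (2016), 721--740.

\bibitem[An]{An} Ancona A., {\it Principe de Harnack \`a la fronti\`ere et th\'eor\`eme de Fatou pour un op\'erateur elliptique dans un domaine lipschitzien}, Ann. Inst. Fourier 28 (1978), 169--213.

\bibitem[BBB]{BBB} Ba\~nuelos R., Bass R.F. and Burdzy K., {\it H\"older domains and the boundary Harnack principle}, Duke Math. J. 64 (1991), 195--200.

\bibitem[BB1]{BB1} Bass R.F. and Burdzy K., {\it A boundary Harnack principle in twisted H\"older domains}, Ann. of Math. 134 (1991), 253--276.

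\bibitem[BB2]{BB2} Bass R.F. and Burdzy K., {\it The boundary Harnack principle for non-divergence form elliptic operators}, J. London Math. Soc. (2) 50 (1994), 157--169.

\bibitem[CC]{CC} Caffarelli L. and Cabr\'e X., {\it Fully nonlinear elliptic equations}, AMS Colloquium Publications 43, Providence, RI, 1995.

\bibitem[CFMS]{CFMS} Caffarelli L., Fabes E., Mortola S. and Salsa S., {\it Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981), 621--640.

\bibitem[CTW]{CTW} Chen S., Trudinger N.S. and Wang X.-J., {\it Sharp maximum estimates for linear uniformly elliptic equations with measurable coefficients}, arXiv:2610.23596.

\bibitem[D]{D} Dahlberg B., {\it Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977), 275--288.

\bibitem[DS1]{DS1} De Silva D. and Savin O., {\it A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020), 2419--2429; arXiv:1909.00062.

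\bibitem[DS2]{DS2} De Silva D. and Savin O., {\it On the boundary Harnack principle in H\"older domains}, Math. Eng. 4 (2022), no. 1, 1--12; arXiv:2005.03079.

\bibitem[FGMS]{FGMS} Fabes E., Garofalo N., Mar\'in-Malave S. and Salsa S., {\it Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoamericana 4 (1988), 227--252.

\bibitem[GT]{GT} Gilbarg D. and Trudinger N., {\it Elliptic partial differential equations of second order}, second edition, Springer-Verlag, Berlin, 1983.

\bibitem[KiS]{KiS} Kim H. and Safonov M., {\it Boundary Harnack principle for second order elliptic equations with unbounded drift}, J. Math. Sci. 179 (2011), 127--143.

\bibitem[M]{M} Mooney C., {\it A proof of the Krylov--Safonov theorem without localization}, Comm. Partial Differential Equations 44 (2019), 681--690.

\bibitem[NT]{NT} Nascimento T.M. and Teixeira E.V., {\it Sharp Hessian integrability for fully nonlinear elliptic supersolutions in low dimensions}, arXiv:2609.06817.

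\bibitem[W]{W} Wu J.-M.G., {\it Comparisons of kernel functions, boundary Harnack principle and relative Fatou theorem on Lipschitz domains}, Ann. Inst. Fourier 28 (1978), 147--167.

\end{thebibliography}

\end{document}
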